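\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Spf}{\mathrm{Spf}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Gm}{\mathbb{G}_\mathrm{m}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bZ}{\mathbb{Z}}

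\begin{document}

\title[Families of finite degree with sparse modular points]{Sparse sets of modular points force a family of finite degree to be ordinary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hattori and Newton proved that a component of the eigencurve of finite degree is finite over the weight space. We consider any system of Hecke eigenvalues of finite degree over the weight space, not assumed to lie on the eigencurve and not including $U_p$. We prove that it is a twist of a Hida family as soon as it is modular at infinitely many points over some closed disc and along some sequence tending to the boundary. Both sets may be arbitrarily sparse, and the forms may be overconvergent of finite slope or classical of any slope. The proof is local at $p$ and applies to every prime and to Galois representations of any dimension.
\end{abstract}

\maketitle

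\section{Introduction}

Fix a prime $p$ and a positive integer $N$ prime to $p$. We write $v$ for the valuation of $\bar{\bQ}_p$ with $v(p)=1$, and put $q=p$ if $p$ is odd and $q=4$ if $p=2$. Let $\Lambda=\bZ_p[[T]]$ and $\cW^0=\Spf(\Lambda)^\rig$. The coordinate $T=\kappa(1+q)-1$ of a weight $\kappa$ identifies each component of the weight space $\cW$ with $\cW^0$. Put
\[
s=\log(1+T)/\log(1+q),
\]
so that $s=k$ at the weight of a classical form of weight $k$, whatever its nebentypus.

Let $\cC_N$ be the eigencurve of tame level $N$. Coleman-Mazur \cite{CM} asked whether it has a non-ordinary component of finite degree over $\cW$. Using the properness theorem of Diao-Liu \cite{DL}, Hattori-Newton \cite[Theorem 1.1]{HN} showed that a component of finite degree is finite over $\cW$. By an argument of Chenevier \cite{Che} it is then ordinary whenever the halo conjecture holds. That conjecture was proved by Buzzard-Kilford for $p=2$ and $N=1$ \cite{BK}, by Liu-Wan-Xiao for quaternionic eigencurves \cite{LWX}, and by Diao-Yao for odd $p$ \cite{DY}.

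These results concern curves already known to lie in $\cC_N$, so that $U_p$ is an analytic function on them and every point is an eigenform of finite slope. Conti \cite{Con} studied families of infinite slope, but he too assumes that a Frobenius eigenvalue varies analytically. We show that, in finite degree, no such assumption is needed. Two infinite sets of points suffice.

A \textit{family of finite degree} is a normal domain $R$, containing $\Lambda$ and finite over it, with elements $a_\ell\in R$ for the primes $\ell\nmid pN$. Put $Y=\Spf(R)^\rig$. We call $x\in Y(\bar{\bQ}_p)$ \textit{modular} if the $a_\ell(x)$ are the $T_\ell$-eigenvalues of an eigenform whose weight has coordinate $T(x)$ and which is either overconvergent of tame level $N$ and finite slope, or classical of weight $k\geq 1$, of some level $\Gamma_1(Np^m)$ and of any slope. A \textit{Hida family} is a homomorphism from the ordinary Hecke algebra of tame level $N$ to a finite extension of $R$.

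\begin{thm}\label{main}
Suppose that a family of finite degree satisfies the following conditions.
\begin{enumerate}
\item[(a)] Infinitely many modular points lie over some closed disc in $\cW^0$.
\item[(b)] There are modular points $x$ with $v(T(x))$ arbitrarily small.
\end{enumerate}
Then, for some Dirichlet character $\eta$ of $p$-power conductor, the $\eta(\ell)a_\ell$ are the eigenvalues of a Hida family. Moreover, every eigenform of finite slope attached to a point $x$ with $v(T(x))$ sufficiently small has slope zero.
\end{thm}

For example, it is enough that the family be classical at infinitely many weights with one nebentypus, and at infinitely many points of weight two. Nothing is assumed on the density of these points or on their slopes. A component of $\cC_N$ of finite degree is modular at all but finitely many weights. Thus we recover the theorem of Hattori-Newton, and we obtain the ordinarity of such components for all $p$ and $N$ (Corollary \ref{CorComp}). Neither the properness of $\cC_N$ nor the halo conjecture is used. Condition (a) cannot be omitted (Remark \ref{twist}). We do not know whether (b) can be omitted.

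The theorem rests on a local statement. By a \textit{representation over $R$} we mean a finite-dimensional representation $V$ over $\Frac(R)$ with a stable finitely generated $R$-lattice on which the action is continuous. It has a specialization $V_x$ at each $x\in Y$. The cyclotomic character has Sen weight $1$. A \textit{period} of $V_x$ is a non-zero $\Gamma$-invariant eigenvector of $\varphi$ in $D^\dagger_\rig(V_x)$, after a finite extension of coefficients. Any eigenvector of $\varphi$ in $D^+_{\mathrm{cris}}(V_x)$ is a period.

\begin{thm}\label{local}
Let $V$ be an $n$-dimensional representation of $G_{\bQ_p}$ over $R$. Let $\alpha_i,\beta_i\in\bZ_p$ with $\alpha_i\neq 0$, and suppose that the Sen weights of $V_x$ are
\begin{equation}\label{Sen}
0,\quad \alpha_2s(x)+\beta_2,\quad\ldots,\quad\alpha_ns(x)+\beta_n
\end{equation}
for infinitely many $x$ over some closed disc. Suppose that there are points $x$ with $v(T(x))$ arbitrarily small at which $V_x$ either has a period or is de Rham with weights $\leq 0$. Then $V$ contains a stable line on which inertia acts through a finite quotient.
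\end{thm}

In \S\ref{SecApp} we deduce a triangularity theorem in any dimension over any $p$-adic field.

Here is an outline of the proof. The main point is to bound the slopes of periods at unrelated points near the boundary. We restrict the $(\varphi,\Gamma)$-module of $V$ to the region $v(X)=\rho\, v(T)$ with $\rho$ irrational. The Sen weight $0$ yields approximate $\Gamma$-invariants there, and the other weights are too far from $0$ to interfere with them. This produces a $\Gamma$-stable line, much as in the decomposition theorem of Dwork-Robba \cite{DR}. Its exponent, in the sense of Robba \cite{Rob}, is an analytic function on $Y$ near the boundary. It approaches $\bZ_p$ and is therefore locally constant. Every period spans this line, and so has slope $O(v(T))$ (Proposition \ref{slope}). The line also forces de Rham points to have periods after a bounded twist (Proposition \ref{dR}).

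The slope bound implies that infinitely many of the periods lie in one family. As in \cite{HN}, its eigenvalues are the roots of a polynomial over $\Lambda$. The constant term is prime to $p$ by Chenevier's argument, and it has no zeros by a local properness statement (Proposition \ref{proper}). Hence it is a unit.

\section{$(\varphi,\Gamma)$-modules on circles}

Let $\Gamma=\Gal(\bQ_p(\mu_{p^\infty})/\bQ_p)$, let $\chi$ be the cyclotomic character and take $\gamma\in\Gamma$ with $\chi(\gamma)=1+q$. As usual $\varphi(X)=(1+X)^p-1$, $g(X)=(1+X)^{\chi(g)}-1$ and $t=\log(1+X)$. We put
\[
\nabla=\lim_{k\to\infty}(\gamma^{p^k}-1)/\log\chi(\gamma^{p^k}),
\]
which is $t\,d/dt$ on functions. We fix compatible primitive $p^j$-th roots of unity $\zeta_j$.

Let $S$ be a $\bZ_p$-algebra which is complete for a valuation $w$ with $w(\bZ_p)\geq 0$. We only require $w(fg)\geq w(f)+w(g)$. For a real number $r$, let $S_r$ be the ring of series $\sum_{j\in\bZ}a_jX^j$ with $w(a_j)+jr\to\infty$, with the valuation $w=w_r=\min_j(w(a_j)+jr)$. For an interval $J$, put $S_J=\bigcap_{r\in J}S_r$. The valuation of a matrix is the least valuation of its entries.

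The letter $F$ denotes a sufficiently large finite extension of $\bQ_p$. If $r$ is irrational, then $F_r$ is a field. Each $f\in F_r^\times$ has a unique dominant monomial, whose degree is $\deg f=\res(df/f)$.

The following decomposition goes back to Tate and to Cherbonnier-Colmez \cite{CC}.

\begin{lem}\label{decomp}
Suppose $r>0$ and $w(p)\geq qp^lr$. Every $f\in S_r$ is uniquely written as
\[
f=\varphi^l(f_l)+\sum_{0\leq k<l}\ \sum_{0<i<p}\varphi^k\bigl((1+X)^i\varphi(f_{k,i})\bigr)
\]
with $f_l\in S_{p^lr}$ and $f_{k,i}\in S_{p^{k+1}r}$, and these have valuation at least $w(f)-p^lr$. The operator $\gamma-1$ preserves each summand. On $f_l$ it raises valuations by at least $(q-1)p^lr$. On $f_{k,i}$ it is the sum of multiplication by $iX^{q/p}$, of valuation $qp^kr$, and an operator raising valuations by strictly more.
\end{lem}
\begin{proof}
Let $r'\leq p^lr$. The dominant monomial of $\varphi(X)$ in $S_{r'}$ is $X^p$. Hence $\varphi:S_{pr'}\to S_{r'}$ is an isometry and $1,X,\ldots,X^{p-1}$ is an orthogonal basis over its image. Passing to the basis $(1+X)^i$ loses at most $(p-1)r'$, and iterating gives the decomposition. Since $\gamma(X)/X\equiv 1+X^{q-1}+X^q \bmod p$, the operator $\gamma-1$ raises valuations on $S_{r'}$ by at least $(q-1)r'$. The rest follows from $q-1>q/p$ and
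\[
\gamma\bigl((1+X)^i\varphi(f)\bigr)=(1+X)^i\varphi\bigl((1+X)^{iq/p}\gamma(f)\bigr).\qedhere
\]
\end{proof}

\begin{lem}\label{nonres}
Let $\kappa\in S$ be such that $\kappa-1$ is invertible and $a=w(\kappa-1)=-w((\kappa-1)^{-1})$ is positive. Suppose that $w(p)\geq pqa$, that $0<r\leq a$ and that $r/a$ is irrational. Then $\gamma-\kappa$ is bijective on $S_r$, and its inverse lowers valuations by at most $(p+1)a$.
\end{lem}
\begin{proof}
Apply Lemma \ref{decomp} with $a<p^lr\leq pa$. We have $qp^kr\neq a$ for all $k$. So on each summand $\gamma-\kappa$ has a single dominant term, which is multiplication by $1-\kappa$ or by $iX^{q/p}$ and has valuation at most $a$. A geometric series gives the inverse.
\end{proof}

\begin{dfn}
Let $r\in(0,1/q)$ be irrational and $\delta>0$. A line over $F_r$ with a continuous semilinear action of $\gamma^{\bZ_p}$ is \textit{$\delta$-trivial} if it has a generator $e$ with $\gamma(e)=ce$ and $w(c-1)\geq\delta$. The \textit{exponent} of a generator $e$ is $\res(a\,dt/t)$, where $\nabla e=ae$.
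\end{dfn}

\begin{lem}\label{exponent}
The exponent of any generator of a $\delta$-trivial line is the sum of an integer and an element of valuation at least $\log_p(1/r)-C$. Here $\log_p$ is the real logarithm to base $p$, and $C$ depends only on $p$ and $\delta$.
\end{lem}
\begin{proof}
Replacing $e$ by $be$ adds $\deg b$ to the exponent, so we may assume $w(c-1)\geq\delta$. Let $l$ be maximal with $qp^lr\leq 1$. Lemma \ref{decomp} gives $\log c=(\gamma-1)g+\varphi^l(b_0)$, where $w(b_0)$ is bounded below in terms of $p$ and $\delta$. Since $\gamma^{p^k}(e)=\prod_{i<p^k}\gamma^i(c)\cdot e$, we obtain
\[
a=\nabla g+\varphi^l(a_0),\qquad a_0=\frac{1}{\log(1+q)}\sum_{k\geq 1}\frac{(1-\gamma)^{k-1}}{k}\,b_0.
\]
On $F_{p^lr}$ the operator $\gamma-1$ raises valuations by at least $1/(pq)$, so $w(a_0)$ is also bounded below. Now $\nabla g\cdot dt/t=dg$ has no residue. Pull-back by $\varphi$ fixes $dt/t$ and multiplies residues by $p$. Thus the exponent is $p^l\res(a_0\,dt/t)$. This residue has valuation at least $w(a_0)$ because $w(t)\leq w(X)$.
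\end{proof}

We give $\Lambda$ its $(p,T)$-adic valuation. We need overconvergence with a radius proportional to $v(T)$. A result of this kind is due to Bellovin \cite{Bel}. We recall how the form we use follows from \cite{BC}.

\begin{prop}\label{oc}
Let $\bV$ be a finite free $\Lambda$-module with a continuous action of $G_{\bQ_p}$. For some $\rho_0\in(0,1/(pq)]$ there is a free $\Lambda_{\rho_0}$-module $D$ with a continuous semilinear action of $\Gamma$ and a commuting Frobenius whose matrix is invertible over $\Lambda_{\rho_0}$, with the following properties. The endomorphisms of $\bV$ act on $D$. For $\lambda\in\cW^0(F)$, the specialization $D_\lambda$ is a model of $D^\dagger_\rig(\bV_\lambda)$ on the annulus
\[
0<v(X)\leq\rho_0\min\{1,v(T(\lambda))\}.
\]
\end{prop}
\begin{proof}
Let $\widetilde{A}$ be the ring of series $\sum_{i\geq 0}a_iT^i$ with $a_i\in\widetilde{\mathbf{A}}^{(0,1]}$ and $\mathrm{val}(a_i)+i\to\infty$, valued by the minimum of these numbers. It contains $\Lambda$, and $(p,T)^k$ has valuation at least $k$. The Tate-Sen conditions for $\widetilde{\mathbf{A}}^{(0,1]}$ \cite[Proposition 4.2.1]{BC} extend coefficientwise to $\widetilde{A}$ with the same constants. Take $k$ large and an open normal subgroup $G_K$ acting trivially on $\bV/(p,T)^k$. By \cite[Proposition 3.2.6]{BC}, the module $\widetilde{A}\otimes\bV$ descends to a free module over the ring of such series with coefficients in $\varphi^{-m}(\mathbf{A}_K^{(0,p^{-m}]})$, for some $m$. After increasing $m$, the uniqueness statement \cite[Lemme 3.2.5]{BC} shows that the matrix of $\varphi^{-1}$, its inverse, and the matrices of the endomorphisms of $\bV$ have entries in this ring. Apply $\varphi^m$ and descend along the finite \'etale Galois extension $\mathbf{A}^\dagger_K/\mathbf{A}^\dagger_{\bQ_p}$. We get a projective module over $\bigcup_{\rho>0}\Lambda_\rho$, which is free because this ring is local. Its specialization at $\lambda$ is an \'etale overconvergent module with associated representation $\bV_\lambda$, hence is $D^\dagger(\bV_\lambda)$.
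\end{proof}

Frobenius identifies the fiber of $D_\lambda$ at $X=\zeta_{j+1}-1$ with the base extension of its fiber at $X=\zeta_j-1$. On these fibers $\nabla$ is the Sen operator. A period $\omega$ of eigenvalue $u$ satisfies $\omega=u\psi(\omega)$, where $\psi$ is the usual left inverse of $\varphi$. Hence it converges on the whole annulus of Proposition \ref{oc}. Periods with distinct eigenvalues are linearly independent horizontal sections, so only finitely many $u$ occur for each $\lambda$. By Kedlaya's slope theory \cite{Ked}, we have $v(u)\geq 0$, and a period with $v(u)=0$ exists if and only if $\bV_\lambda$ has non-zero inertia invariants.

The next lemma is a version of Kisin's finite slope subspace \cite{Kis} in which $p$ need not be invertible.

\begin{lem}\label{linear}
Suppose that $S$ is a $\Lambda$-algebra with $w(\Lambda)\geq 0$. Let $u\in S^\times$ and $0<r\leq\rho_0\min\{w(p),w(T)\}$. There is a system of homogeneous linear equations over $S$, in finitely many unknowns, whose solutions correspond to the elements of $(D\otimes S_{(0,r]})^{\Gamma=1,\varphi=u}$. This correspondence is compatible with, and remains valid after, any specialization $y:S\to F$ such that $v\circ y\geq cw$ for some $c>0$.
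\end{lem}
\begin{proof}
Put $J=[r/p,r]$. A solution over $S_J$ extends uniquely to $S_{(0,r]}$ by means of $\varphi$. Using a basis of $D$, define an operator on $D\otimes S_J$ by
\[
K(\omega)=(u^{-1}\varphi\omega)_{\geq 0}+(u\psi\omega)_{<0},
\]
where the subscripts indicate the powers of $X$ retained. Let $P$ be the projection to the monomials $X^j$ with $|j|\leq j_0$. The maps $\varphi$ and $\psi$ are bounded, with values in $D\otimes S_{J/p}$ and $D\otimes S_{pJ}$. Hence $(1-P)K$ is a strict contraction for $j_0$ large, and so are its specializations. A solution satisfies $K\omega=\omega$, so that $\omega=\Xi(P\omega)$ with $\Xi=(1-(1-P)K)^{-1}$. Also $P\Xi=P$. We take as unknowns the coordinates of a vector $z$ in the image of $P$, and as equations the coefficients of $(\varphi-u)\Xi z$ and of $(g-1)\Xi z$ for $g\in\Gamma$.
\end{proof}

\section{Slopes near the boundary}\label{SecBd}

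Until the end of \S\ref{SecFam}, let $V$ be a representation of $G_{\bQ_p}$ over $R$ with the Sen weights (\ref{Sen}) at infinitely many points over a closed disc. The smooth curve $Y$ is connected \cite[Lemma 7.3.5]{dJ} and the Sen polynomial is analytic, so (\ref{Sen}) holds everywhere. The ring $R$ is free over $\Lambda$, say of rank $d$. The $\Lambda$-reflexive hull $\bV$ of a lattice in $V$ is free of rank $nd$. Let $D$ be the associated module, with its action of $R$. If $Y$ is \'etale over $\lambda$, which holds near the boundary, then $D_\lambda=\bigoplus_{x\mapsto\lambda}D_x$ with $D_x$ attached to $V_x$. Put
\[
\kappa_i=(1+T)^{\alpha_i}(1+q)^{\beta_i}\qquad(2\leq i\leq n).
\]

Fix an irrational $\rho\in(0,\rho_0)$. For a real number $\mu\geq 1$, let $A^\mu$ be the ring of series $\sum_{i\in\bZ}a_iT^i$ with $a_i\in\bZ_p$ and $\mu v(a_i)+i\to\infty$, valued by the minimum of these numbers. Put $B^\mu=(A^\mu)_\rho$ and write $w^\mu$ for its valuation. Both $B^\mu$ and $w^\mu$ increase with $\mu$. An element of $B^\mu$ prime to $p$ has a unique dominant monomial, with unit coefficient, once $\mu$ is large. Hence $\cB=\bigcup_\mu B^\mu[1/p]$ is a field.

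Write $\tau(x)=v(T(x))$, $r(x)=\rho\tau(x)$ and $Y^\mu=\{x\in Y\mid\tau(x)\leq 1/\mu\}$. A point $x\in Y^\mu(F)$ gives a map $B^\mu\to F_{r(x)}$ with $w(f(x))\geq\tau(x)w^\mu(f)$. Finally put $\mu_j=\rho/v(\zeta_j-1)$, so that $\mu_{j+1}=p\mu_j$. Let $E_j$ be the field of series $\sum_{i\in\bZ}a_iT^i$ with $a_i\in\bQ_p(\zeta_j)$ and $\mu_jv(a_i)+i\to\infty$, valued in the same way. The substitution $X=\zeta_j-1$ is a $\Gamma$-equivariant map $B^{\mu_j}\to E_j$. On $E_j$ the automorphism $\gamma$ has order $p^j/q$. Put $\gamma_j=\gamma^{p^j/q}$.

\begin{lem}\label{approx}
There is a constant $C$ such that the following hold for all large $j$.
\begin{enumerate}
\item The kernel of $\gamma_j-1$ on $D\otimes E_j$ is free of rank one over $R\otimes_\Lambda E_j$.
\item In some basis of $D\otimes B^{\mu_j}$, the matrix of $\gamma$ is $M^0+M^1$ with $w^{\mu_j}(M^0)\geq -C$ and $w^{\mu_j}(M^1)\geq\mu_j-C$. The matrix $M^0$ is upper triangular, its first $d$ diagonal entries are $1$ and the others are among the $\kappa_i$.
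\end{enumerate}
\end{lem}
\begin{proof}
We claim that the $R$-linear characteristic polynomial of $\gamma_j$ on $D\otimes E_j$ is
\[
(Z-1)\prod_{i=2}^n(Z-\kappa_i^{p^j/q}).
\]
The fiber of $D$ at $\zeta_j-1$ is defined over the disc $v(T)\geq 1/\mu_j$, so it suffices to check this over the fixed disc $v(T)\geq 1$. There this fiber is a base extension of the fiber at $\zeta_{j_0}-1$ for a fixed $j_0$. On the latter $\gamma_j=\exp(\log\chi(\gamma_j)\nabla)$ for large $j$. So the claim follows from (\ref{Sen}), and it implies (1).

If $\kappa\in\{1,\kappa_2,\ldots,\kappa_n\}$ and $\kappa^{p^j/q}$ is an eigenvalue of $\gamma_j$ on a subquotient of $D\otimes E_j$, Hilbert's Theorem 90 gives a non-zero vector there with $\gamma(e)=\kappa e$. Thus we obtain a $\gamma$-stable full flag whose graded pieces have such generators, with $\kappa=1$ for the first $d$ pieces. Choose a basis of the standard lattice adapted to this flag. After multiplication by powers of $T$, the generators have valuations in $[0,1)$. We get $P\in\mathit{GL}_{nd}(E_j)$ with $w(P)\geq 0$ and $w(P^{-1})\geq -1$ such that $M^0=P^{-1}M\gamma(P)$ has the required shape, where $M$ is the matrix of $\gamma$ on $D$.

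Every element of $E_j$ is the image of a unique series in $T^{\pm1},X^{\pm1}$ with coefficients in $\{0,\ldots,p-1\}$. This series has the same valuation, because $\rho$ is irrational. Lift in this way $P$, $P^{-1}$ and the off-diagonal entries of $M^0$, keeping the diagonal of $M^0$. Call the lifts $P$, $P'$ and $M^0$. The entries of $PP'-1$ and $M\gamma(P)-PM^0$ lie in $B^1$, have $w^1$ bounded below independently of $j$, and vanish in $E_j$.

Let $f$ be such an entry. Write $f=f_0+pf_1$, where $f_0$ has coefficients in $\{0,\ldots,p-1\}$. Then $w^{\mu_j}(pf_1)\geq w^1(f)+\mu_j-1$. The same bound holds for $f_0$, since $f_0$ and $-pf_1$ have the same image in $E_j$. Hence $P$ is invertible over $B^{\mu_j}$ for large $j$, and (2) follows.
\end{proof}

\begin{prop}\label{line}
There exist $\mu$, $\delta>0$ and a direct summand $L$ of $D\otimes B^\mu$, stable under $R$ and $\Gamma$, with the following properties.
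\begin{enumerate}
\item The module $L[1/p]$ is free of rank one over $R\otimes_\Lambda B^\mu[1/p]$, and $\gamma_j$ acts trivially on $L\otimes E_j$ whenever $\mu_j\geq\mu$.
\item For all $F$, all $x\in Y^\mu(F)$ and all $l\geq 0$, the pull-back of $L_x$ by $\varphi^l$ is the unique $\delta$-trivial line in $D_x\otimes F_{r(x)/p^l}$.
\end{enumerate}
\end{prop}
\begin{proof}
Say that a matrix is of \textit{type $1$} (resp.\ \textit{type $\kappa$}) if it is the sum of an upper triangular matrix of valuation $\geq -C$, with diagonal entries equal to $1$ (resp.\ among the $\kappa_i$), and an error of valuation $\geq C'$. We use the same words for a free module on which $\gamma$ acts by such a matrix. For $M'$ of type $\kappa$ and $M''$ of type $1$, consider
\[
\Psi(y)=M'\gamma(y)-yM''
\]
on rectangular matrices over $B^\mu$. Without the errors, $\Psi$ is triangular for a suitable ordering of the entries of $y$, with diagonal operators $\kappa_i\gamma-1$. For large $\mu$, Lemma \ref{nonres} applies to $\kappa_i^{-1}\in A^\mu$ with $a=p^{v(\alpha_i)}$. So we can fix $C'$ such that $\Psi$ is always bijective and $\Psi^{-1}$ lowers valuations by at most a constant independent of $\mu$. In particular, every $\gamma$-equivariant map from a module of type $1$ to a module of type $\kappa$ is zero.

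Write the matrix of Lemma \ref{approx} (2) in blocks $M_{11},M_{12},M_{21},M_{22}$, with $M_{11}$ of size $d$. The columns of $\binom{1}{y}$ span a $\gamma$-stable summand if and only if
\[
M_{22}\gamma(y)-yM_{11}=-M_{21}+yM_{12}\gamma(y).
\]
For $j$ at least some $j_1$, the contraction principle gives a solution with $w^{\mu_j}(y)\geq\mu_j-O(1)$. Let $L^j$ be the resulting summand. The matrix of $\gamma$ is $M_{11}+M_{12}\gamma(y)$ on $L^j$ and $M_{22}-yM_{12}$ on the quotient. These are of type $1$ and type $\kappa$, with errors of valuation at least $\mu_j-O(1)$. The vanishing of equivariant maps shows that $L=L^{j_1}$ is stable under $R$ and $\Gamma$, and that $L\otimes B^{\mu_j}=L^j$ for $j\geq j_1$.

The operator $\gamma-1$ is surjective on $(D\otimes B^{\mu_j})/L^j$, hence on its quotient $(D\otimes E_j)/(L\otimes E_j)$. It is injective on the latter by finite-dimensionality. By Hilbert's Theorem 90 and a count of dimensions, $L\otimes E_j$ is the kernel of $\gamma_j-1$. The idempotents of the \'etale $\cB$-algebra $R\otimes\cB$ are defined over $B^{\mu_j}[1/p]$ for large $j$, and the ranks of their images can be computed over $E_j$. Thus Lemma \ref{approx} (1) shows that $L\otimes\cB$ is free of rank one over $R\otimes\cB$. Increasing $\mu$, we obtain (1).

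Let $x$ be near the boundary and choose $j$ with $\mu_j\leq 1/\tau(x)<p\mu_j$. Let $e_1,\ldots,e_d\in L_x$ be the images of the basis of $L^j$. At $x$, the triangular part of the matrix of $\gamma$ has valuation $\geq -C\tau(x)$ and the error has valuation $\geq 1/(2p)$. Put $\delta=1/(8pd)$, identify $L_x$ with $F_{r(x)}$, and choose $i$ minimizing $w(e_i)+2i\delta$. Then $w(e_k/e_i)\geq 2\delta$ for $k<i$, and $w(e_k/e_i)\geq -2d\delta$ for all $k$. Hence $\gamma(e_i)=ce_i$ with
\[
w(c-1)\geq\min\{2\delta-C\tau(x),\ 1/(2p)-2d\delta\}\geq\delta.
\]
So $L_x$ is $\delta$-trivial, and so are its pull-backs by $\varphi^l$.

Finally, Lemma \ref{nonres} is uniform in $r$. Repeating the first paragraph over $F_{r(x)/p^l}$, we find that $\gamma-1$ is invertible on the pull-back of $D_\lambda/L_\lambda$, where $\lambda$ is the image of $x$. Its inverse loses $O(\tau(x))$, uniformly in $l$. The image $\bar{e}$ there of a suitable generator of a $\delta$-trivial line satisfies $w((\gamma-1)\bar{e})\geq w(\bar{e})+\delta$. For small $\tau(x)$ this forces $\bar{e}=0$.
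\end{proof}

\begin{lem}\label{const}
Let $f$ be an analytic function on $Y^\mu$ such that the distance from $f(x)$ to $\bZ_p$ tends to $0$ as $\tau(x)\to 0$. Then $f$ takes finitely many values on $Y^{\mu'}$ for large $\mu'$.
\end{lem}
\begin{proof}
The number of connected components of $Y^{\mu'}$ is at most $d$ and is non-decreasing in $\mu'$, so we may assume it constant. Consider one component. For each $k$, its part near the boundary is connected, so $f$ maps it into one of the discs $v(z-i)\geq k$ with $i\in\bZ$. Thus $f$ tends to a constant $f_0\in\bZ_p$ on this component. The non-leading coefficients of the characteristic polynomial of $f-f_0$ are Laurent series in $T$ whose Gauss norms tend to $0$ as $|T|\to 1$. They vanish, and $f=f_0$.
\end{proof}

\begin{prop}\label{slope}
There exist $\mu$ and $C$ such that, for any $x\in Y^\mu$, all periods of $V_x$ are proportional and their eigenvalue $u$ satisfies $v(u)\leq C\tau(x)$.
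\end{prop}
\begin{proof}
Let $e$ be a generator of $L[1/p]$. Let $\cS$ be the ring of Laurent series in $T$ and $X$ over $\bQ_p$ which converge for $w^{\mu'}$ for every $\mu'\geq\mu$. For each of these valuations $\gamma^{p^k}$ tends to $1$ in operator norm. Hence $\nabla e=ae$ with $a\in R\otimes_\Lambda\cS$. By Proposition \ref{line} (1), $a$ vanishes at $X=\zeta_j-1$ whenever $\mu_j\geq\mu$.

Expand $a$ in a $\Lambda$-basis of $R$ and in powers of $T$. Each coefficient is a function on the annulus $0<v(X)\leq\rho/\mu$ which vanishes at all zeros of $t$, so it is divisible by $t$. Since Gauss norms are multiplicative, $a/t\in R\otimes_\Lambda\cS$. Therefore $\ex=\res(a\,dt/t)$ is an analytic function on $Y^\mu$, whose value at $x$ is the exponent of the generator $e_x$ of $L_x$. By Lemmas \ref{exponent} and \ref{const}, we may assume that $\ex$ takes finitely many values.

Let $\omega$ be a period of $V_x$ and put $r=r(x)$. Over $F_r$ it spans a $\delta$-trivial line, so $\omega=be_x$ with $b\in F_r^\times$. The ratio of two periods is killed by $\nabla$ and hence is constant. The equation $\nabla\omega=0$ gives $\deg b=-\ex(x)$, so $\deg b$ is bounded independently of $x$.

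The projection $D_\lambda\to D_x$ is given by the diagonal idempotent of $\Frac(R)\otimes_{\Frac(\Lambda)}\Frac(R)$. So the coordinates of $e_x$ in the basis of $D$ are the values at $x$ of fixed elements of $R\otimes\cB$. Each of these is the product of an idempotent and a unit $f$. The function $x\mapsto\deg f(x)=\res(df/f)(x)$ is analytic near the boundary and integer valued, hence bounded by Lemma \ref{const}. Thus the non-zero coordinates of $\omega$ have bounded degree in $F_r$. The same holds in $F_{r/p}$, where $\omega=u^{-1}\varphi(b)\varphi(e)_x$.

The valuation of a coordinate is a concave function of the radius, with these degrees as slopes at $r$ and $r/p$. It follows that $w_r(\omega)-w_{r/p}(\omega)=O(\tau(x))$. The matrix of $\varphi$ and its inverse have valuation at least $-O(\tau(x))$ at $x$. Hence
\[
v(u)=w_{r/p}(\varphi\omega)-w_{r/p}(\omega)=w_r(\omega)-w_{r/p}(\omega)+O(\tau(x))=O(\tau(x)).\qedhere
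\]
\end{proof}

\section{De Rham points}

\begin{prop}\label{dR}
There is a finite set of finite order characters $\eta$ of $\Gamma$ with the following property. If $\tau(x)$ is sufficiently small and $V_x$ is de Rham with weights $\leq 0$, then $V_x\otimes\eta^{-1}$ has a period for one of these $\eta$.
\end{prop}
\begin{proof}
By the $p$-adic monodromy theorem, $V_x$ is semistable over a finite Galois extension $K/\bQ_p$. We may assume that $K(\mu_{p^\infty})/K$ is totally ramified. Let $K_0$ be the maximal unramified subfield of $K$. Take $F$ Galois over $\bQ_p$, containing $K$ and the $[K:\bQ_p]$-th roots of unity. Let $I$ be the inertia group of $G_{\bQ_p}$ and $I'=I\cap\ker\chi$. By \cite[\S 3]{Ber}, since the weights are $\leq 0$, we have
\[
\Delta:=D_{\mathrm{st},K}(V_x)=\bigl(D^\dagger_\rig(V_x)\otimes\mathbf{B}^\dagger_{\rig,K}[\log X]\bigr)^{\Gamma_K},
\]
and $\Delta$ trivializes this module after inverting $t$. Write $\Delta=\bigoplus_\sigma\Delta_\sigma$, where $\sigma$ runs over the embeddings $K_0\to F$.

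Put $r=r(x)/p^l$ with $l$ large. The base extension of $\mathbf{B}^\dagger_{\rig,K}$ to $F_r$ is a product $\prod_\sigma H_\sigma$. Each $H_\sigma$ is a field of Laurent series over $F$ on a circle, and is Galois over $F_r$ with group $I'/(I'\cap G_K)$. We have
\[
D_x\otimes H_\sigma[\log X]=\Delta_\sigma\otimes_FH_\sigma[\log X].
\]
The ring $H_\sigma[\log X]$ has constants $F$ and no non-trivial $\nabla$-stable ideal. So the pull-back of $L_x$ by $\varphi^l$ is spanned over it by a line $P_\sigma\subseteq\Delta_\sigma$. This line is stable under the monodromy operator, hence killed by it. The sum $\bigoplus_\sigma P_\sigma$ is stable under $G_{\bQ_p}$, and $I$ acts on $P_\sigma$ by a character $\eta_\sigma$.

For a character $\eta$ of $I/(I\cap G_K)$, put $\cL(\eta,\sigma)=(\eta\otimes H_\sigma)^{I'}$. It is a line over $F_r$ with an action of $\Gamma=I/I'$. A line in $\Delta_\sigma$ which is killed by monodromy and has character $\eta$ gives a copy of $\cL(\eta,\sigma)$ in $D_x\otimes F_r$, and is determined by this copy. In particular $\cL(\eta_\sigma,\sigma)$ is $\delta$-trivial.

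Suppose $\varphi(\Delta_\sigma)=\Delta_{\sigma'}$. We claim that $\cL(\eta_\sigma,\sigma')$ is $\delta$-trivial. Choose $\theta\in\Gal(F/\bQ_p)$ with $\theta\sigma=\sigma'$ which fixes the $p$-power roots of unity in $F$. Transport by $\theta$ shows that $\cL(\theta\eta_\sigma,\sigma')$ is $\delta$-trivial. The character $\eta'=\eta_\sigma/\theta\eta_\sigma$ has order $m$ prime to $p$, and it remains to treat $\cL(\eta',\sigma')$. If $e$ is a generator and $\gamma(e)=ce$, then $c^m=\gamma(b)/b$ for some $b\in F_r^\times$. We have $w(c-1)>0$ by continuity, since $\gamma$ acts trivially on the residue field. On the generator $b^{-m'}e$, the operator $\gamma$ acts by $c^{1-mm'}$. This tends to $1$ as the integer $m'$ tends to $1/m$ in $\bZ_p$, which proves the claim.

The uniqueness in Proposition \ref{line} now gives $\varphi(P_\sigma)=P_{\sigma'}$. So $\eta=\eta_\sigma$ is independent of $\sigma$, and is invariant under conjugation by $G_{\bQ_p}$. It therefore extends to $G_{\bQ_p}$, and by local class field theory it comes from a character of $\Gamma$. Then $D_{\mathrm{cris}}(V_x\otimes\eta^{-1})\neq 0$. As the weights are $\leq 0$, this yields a period.

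It remains to bound $\eta$. Since $\cL(\eta,\sigma)$ is $\delta$-trivial, some $b\in F_r^\times$ satisfies $w((\gamma-\eta(\gamma)^{-1})b)\geq w(b)+\delta$. Put $a=v(\eta(\gamma)-1)$. We may assume that $l$ was chosen so large that $r\leq a$. If $a\leq 1/(pq)$, Lemma \ref{nonres} gives $\delta\leq(p+1)a$. Thus $a$ is bounded below independently of $x$, and $\eta(\gamma)$ has bounded order.
\end{proof}

\section{Families of periods and their properness}\label{SecFam}

As in \cite{DL}, we prove properness by comparing a period with its expansion at $t=0$. Here we control the comparison by concavity.

\begin{prop}\label{proper}
Let $\mathbb{D}$ be a closed disc with coordinate $y$ and a non-constant map to $\cW^0$. Let $u$ be a function on $\mathbb{D}$ such that $\bV_y$ has a period of eigenvalue $u(y)$ for every $y\neq 0$. Then $u(0)\neq 0$.
\end{prop}
\begin{proof}
Suppose $u(0)=0$. We may shrink $\mathbb{D}$, extend scalars and extract a root of $y$. So we may assume that $R\otimes_\Lambda\Frac(\cO(\mathbb{D}))$ is split and that, with $h=v(y)$,
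\[
v(u(y))=mh+\mathrm{const},\qquad v(s(y)-s(0))=m'h+\mathrm{const}
\]
for some integers $m,m'\geq 1$. Choose $\zeta=\zeta_j$ such that $D$ is defined over $\mathbb{D}$ for $0<v(X)\leq p^2r_0$, where $r_0=v(\zeta-1)$.

Let $H$ be a large integer and $S$ the affinoid algebra of the annulus $H\leq h\leq H^2$. It is a principal ideal domain. The system of Lemma \ref{linear} has a non-zero solution at each point. Hence its solutions over $S$ form a non-zero saturated module, on which $R$ acts. A primitive eigenvector for $R$ gives a family $\omega$ of periods with $\omega(y)\neq 0$ for all $y$. Let $\nu(h,r)$ be its Gauss valuation at $v(y)=h$, $v(X)=r$. This function is concave, with integer slopes in each variable. The implied constants below are independent of $H$.

The equation $\varphi\omega=u\omega$ gives
\begin{equation}\label{Frob}
\nu(h,r)-\nu(h,r/p)=mh+O(1)\qquad(r_0/p\leq r\leq p^2r_0).
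\end{equation}
By concavity, the slopes of $\nu(h,\cdot)$ on $[r_0/p,pr_0]$ are $O(h)$. So a coordinate of $\omega$ of least valuation at $(h,r_0)$ has $O(h)$ zeros on the circle $v(X)=r_0$. Expand $\omega=\sum_k\omega_k\xi^k$ in $\xi=X-(\zeta-1)$, and write $w_h$ for the Gauss valuation in $y$. It follows that
\begin{equation}\label{jet}
w_h(\omega_k)+kr_0=\nu(h,r_0)\quad\text{for some }k=O(h).
\end{equation}
The same argument at a point $y$ shows that $\omega_k(y)\neq 0$ for some $k=O(v(y))$.

Near $\xi=0$, the equation $\nabla\omega=0$ reads
\[
(k+\Theta_0)\omega_k=-\sum_{i=1}^k\Theta_i\omega_{k-i}.
\]
Here the $\Theta_i$ are matrices over $\cO(\mathbb{D})$ of valuation at least $-O(i+1)$, and $\Theta_0$ is the Sen operator. If $\vartheta$ is one of the non-zero weights (\ref{Sen}), then $w_h(i+\vartheta)=O(h)$ for all integers $i$, since $\vartheta$ is non-constant. If $i_0\in[1,k]$ maximizes $w_h(i+\vartheta)$, then $w_h(i+\vartheta)\leq v(i-i_0)$ for $i\neq i_0$. Hence
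\[
\sum_{i=1}^kw_h(\det(i+\Theta_0))\leq O(k+h).
\]
The recursion gives $w_h(\omega_k)\geq w_h(\omega_0)-O(k+h)$. Combining this with (\ref{jet}) and the trivial bound $\nu(h,r_0)\leq w_h(\omega_0)$, we obtain
\begin{equation}\label{compare}
\nu(h,r)=w_h(\omega_0)+O(h)\qquad(r_0/p\leq r\leq pr_0).
\end{equation}

The part of $\ker\Theta_0$ on which $R$ acts by a given homomorphism is generated over $\cO(\mathbb{D})$ by a nowhere vanishing vector $z$. Thus $\omega_0=gz$ with $g\in S$. If $g(y)=0$, then the first non-zero $\omega_k(y)$ has $1\leq k\leq O(H^2)$, and $k+\alpha_is(y)+\beta_i=0$ for some $i$. Then
\[
v(k+\alpha_is(0)+\beta_i)=m'v(y)+\mathrm{const}.
\]
Two zeros with the same $i$ and different valuations would give positive integers $k\neq k'$ of size $O(H^2)$ with $v(k-k')\geq H-O(1)$. This is impossible for large $H$. So the zeros of $g$ lie on at most $n-1$ circles, and $g$ is a unit on an annulus $H_1\leq h\leq H_2$ with $H_2/H_1\to\infty$ as $H\to\infty$. Dividing $\omega$ by the dominant monomial of $g$ there, we deduce from (\ref{compare}) that $\nu(h,r)=O(h)$ on this annulus.

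Put $H_0=\sqrt{H_1H_2}$. A subsequence of the concave functions $\nu(H_0h,r)/H_0$ converges to a concave function $f$ on $(0,\infty)\times(r_0/p,pr_0)$. We have $f(h,r)=O(h)$, and the slopes of $f(\cdot,r)$ are integers. Thus $f_\infty(r)=\lim_{h\to\infty}f(h,r)/h$ is concave and integer valued on an open interval, hence constant. But (\ref{Frob}) gives $f_\infty(r)-f_\infty(r/p)=m\neq 0$ for $r_0<r<pr_0$. This is a contradiction.
\end{proof}

\begin{prop}\label{unram}
Suppose that $V_x$ has a period for points $x$ with $\tau(x)$ arbitrarily small. Then $V$ has non-zero inertia invariants.
\end{prop}
\begin{proof}
Let $Z\subseteq\cW^0\times\Gm$ be the set of $(\lambda,u)$ such that $\bV_\lambda$ has a period of eigenvalue $u$. It is an analytic subset, defined locally by the maximal minors of the system of Lemma \ref{linear}. Its fibers over $\cW^0$ are finite and $v(u)\geq 0$ on it. By Proposition \ref{slope}, it contains a sequence of points with $\tau\to 0$ and $v(u)\leq C\tau$, where we may take $C>0$.

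We first show that $Z$ contains a curve. Apply Lemma \ref{linear} to $S=(A^\mu)_{[-2C,2C]}$, with its variable called $u$. In the region $\tau\leq 1/\mu$, $|v(u)|\leq 2C\tau$, the set $Z$ is cut out by a collection of elements of $S$, each of which is a bounded function there. One of them, say $f$, is non-zero, and we may divide it by a power of $p$ to make it prime to $p$. Choose a rational $C'\in(C,2C)$ such that $f\bmod p$ has a unique dominant monomial on each of $v(u)=\pm C'\tau$. After increasing $\mu$, the same holds for $f$. By Weierstrass preparation, the zero locus of $f$ in $|v(u)|\leq C'\tau$ is finite flat over the annulus $\tau\leq 1/\mu$. Some irreducible component $Z_0$ of it contains infinitely many terms of our sequence. If $g$ is any member of the collection, its norm from the normalization of $Z_0$ is a bounded Laurent series over $\bQ_p$ with zeros tending to the boundary. Such a series is zero. Hence $g$ vanishes on $Z_0$, and $Z_0\subseteq Z$.

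Let $Z_1$ be a one-dimensional irreducible component of $Z$. In the coordinate $u^{-1}$ it is closed in $\cW^0\times\bA^1$ and avoids $|u^{-1}|<1$. On each closed polydisc it has a reduced equation equal to $1$ at $u^{-1}=0$. These equations converge as the polydiscs grow. The limit is a Fredholm series defining $Z_1$, with coefficients in $\Lambda$ because $v(u)\geq 0$. As the fibers are finite, this series is a polynomial \cite[\S 2]{HN}. So there is a monic $Q\in\Lambda[U]$ of positive degree, with $Q(0)\neq 0$, whose non-zero roots at any $\lambda$ are eigenvalues of periods.

By Proposition \ref{slope}, the valuation of $Q(0)$ tends to $0$ at the boundary, so $p\nmid Q(0)$. If $Q(0)$ vanished at some $\lambda$, a parametrization of a branch of $Q=0$ through $(\lambda,0)$ would contradict Proposition \ref{proper}. Thus $Q(0)\in\Lambda^\times$, and every $\bV_\lambda$ has a period with $v(u)=0$. So every $\bV_\lambda$ has non-zero inertia invariants. The maximal minors of the linear system defining the inertia invariants of $\bV$ therefore vanish identically.
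\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{local}]
By Proposition \ref{dR}, there is a finite order character $\eta$ of $\Gamma$ such that $V_x\otimes\eta^{-1}$ has a period along a sequence tending to the boundary. We pass to the normalization of a component of $R\otimes_{\bZ_p}\bZ_p[\eta]$ containing infinitely many of these points, and apply Proposition \ref{unram} to $V\otimes\eta^{-1}$. It follows that $I\cap\ker\eta$ has non-zero invariants in $V$. They form a subrepresentation with all Sen weights zero, which is a line by (\ref{Sen}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
To each modular point $x$ is attached a semisimple two-dimensional representation $W_x$ of $G_\bQ$, unramified outside $pN$, in which the geometric Frobenius at $\ell$ has trace $a_\ell(x)$. Its Sen weights are $0$ and $1-s(x)$. For a classical form, $W_x$ is de Rham at $p$. For an overconvergent form of finite slope, it has a period whose eigenvalue is the $U_p$-eigenvalue (\cite[Theorem 6.3]{Kis}, see also \cite{Liu}).

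There are infinitely many modular points, so the compact ring $R$ embeds as a closed subring of the product of their residue fields. By the Chebotarev density theorem, the traces of the $W_x$ come from a continuous pseudocharacter with values in $R$, as in \cite{Wil}. After a finite extension of $R$, it is the trace of a semisimple representation $V$ over $\Frac(R)$ \cite{Tay}. The trace form on the algebra spanned by $G_\bQ$ is non-degenerate. This shows that $V$ is a representation over $R$ in our sense, and that $V_x$ is semisimple for all but finitely many $x$. So $V_x\simeq W_x$ at all but finitely many modular points. By (a), the results of \S\S\ref{SecBd}--\ref{SecFam} apply to $V|_{G_{\bQ_p}}$.

Suppose first that forms of finite slope occur at points with $\tau(x)$ arbitrarily small. By Proposition \ref{unram}, every $V_x$ has a period with unit eigenvalue. Near the boundary all periods are proportional by Proposition \ref{slope}, so these forms have slope zero. This proves the last assertion of the theorem, which is vacuous in the remaining case. The ordinary Hecke algebra is finite over $\Lambda$. Hence infinitely many of these forms lie on one of its irreducible components $\Spec(R')$. Some irreducible component of $\Spec(R\otimes_\Lambda R')$ contains infinitely many of the resulting points. On it we have $T_\ell=a_\ell$ for all $\ell\nmid pN$, as required.

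In the remaining case, (b) provides classical points tending to the boundary. By Proposition \ref{dR}, after a fixed twist of $p$-power conductor infinitely many of the $V_x$ have periods. By local-global compatibility at $p$, the twisted forms then have the same eigenvalues away from $pN$ as eigenforms of finite slope. This compatibility is \cite{Sai} for cusp forms of weight $k\geq 2$, and is classical for weight one and for Eisenstein series. The twist does not change the Sen weights, and it multiplies $1+T$ by a fixed root of unity. We conclude by applying the previous paragraph to the twist, forming $R\otimes_\Lambda R'$ with the twisted weight.
\end{proof}

\begin{rmk}\label{twist}
Condition (a) is necessary. Let $f$ be a newform of weight $k$ and level $N$, with coefficients in a $p$-adic integer ring $\cO$, whose Galois representation is absolutely irreducible at $p$. Put $R=\cO[[z]]$ and
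\[
1+T=(1+q)^k(1+z)^2,\qquad a_\ell=a_\ell(f)(1+z)^{\log\ell/\log(1+q)}.
\]
Whenever $1+z$ is a root of unity, the specialization is a twist of $f$. So (b) holds, but no twist of this family is ordinary.
\end{rmk}

\section{Applications}\label{SecApp}

\begin{cor}\label{CorComp}
For any $p$ and $N$, every irreducible component of $\cC_N$ of finite degree is ordinary, and in particular finite over $\cW$.
\end{cor}
\begin{proof}
Such a component $C$ is finite over a Fredholm hypersurface defined by a polynomial \cite[\S\S 2, 4]{HN}. So it is finite over the complement of a finite subset of $\cW^0$. The functions $T_\ell$ are bounded by $1$. Hence the characteristic polynomial of any element of $\Lambda[T_\ell\mid\ell\nmid pN]\subseteq\cO(C)$ has coefficients in $\Lambda$. These polynomials have bounded degree, so the normalization $R$ of this domain is finite over $\Lambda$. Every point of $C$ gives a modular point of $Y$. By Theorem \ref{main}, $C$ contains points of slope zero. The ordinary locus is open and closed in $\cC_N$, so it contains $C$.
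\end{proof}

The next corollary is the form of Theorem \ref{local} suited to families of Hilbert, Siegel or unitary eigenforms. Let $K/\bQ_p$ be finite, and suppose that $R[1/p]$ contains a Galois closure of $K$. Let $V$ be an $n$-dimensional representation of $G_K$ over $R$. Fix integers $\alpha_1>\cdots>\alpha_n$ and integers $\beta_{i,\sigma}$, where $\sigma$ runs over the embeddings of $K$. Put $k_{i,\sigma}=\alpha_is+\beta_{i,\sigma}$. Call $x\in Y$ \textit{geometric} if $s(x)\in\bZ$, if $V_x$ is de Rham with $\sigma$-weights $k_{i,\sigma}(x)$, and if $k_{i,\sigma}(x)\geq k_{i+1,\sigma'}(x)$ for all $i$, $\sigma$ and $\sigma'$.

\begin{cor}\label{CorFlag}
Suppose that infinitely many geometric points lie over some closed disc, and that there are geometric points with $v(T(x))$ arbitrarily small. Then $V$ has a $G_K$-stable flag $V_1\subset\cdots\subset V_n=V$ such that $V_i/V_{i-1}$ is a character with Sen weights $k_{i,\sigma}$.
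\end{cor}
\begin{proof}
Let $V'$ be the induction of $V$ to $G_{\bQ_p}$. Its Sen weights are all the $k_{j,\sigma}$. Twist $\bigwedge^{i[K:\bQ_p]}V'$ by a $\Lambda$-valued character of $\Gamma$ so that the weight $\sum_{j\leq i,\,\sigma}k_{j,\sigma}$ becomes $0$. The other weights are then of the form $\alpha s+\beta$ with $\alpha<0$. At geometric points the twist is de Rham with weights $\leq 0$. Theorem \ref{local} gives a stable line of weight $0$.

At a point with $s(x)\notin\bQ$, this line becomes, over the completion of $\bar{\bQ}_p$, the top exterior power of the sum of the generalized Sen eigenspaces for the $k_{j,\sigma}(x)$ with $j\leq i$. So it satisfies the Pl\"ucker relations, and it defines a subrepresentation $V'_i\subseteq V'$. The same description shows that the $V'_i$ are nested. It also shows that they are preserved by the $G_K$-equivariant projector of $V'$ onto $V$, which commutes with the Sen operator. Their images in $V$ form the required flag.
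\end{proof}

\end{document}
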